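\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\om}{{\underline{\omega}}}
\newcommand{\br}[1]{\langle #1\rangle}
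\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Leb}{Leb}

\title[Sharp mixing and dissipation cutoff in any spatial dimension]{The sharp mixing scale and the dissipation cutoff for smooth random velocity fields in any spatial dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the advection-diffusion equation on the $d$-dimensional torus, driven by a smooth divergence-free velocity field that is renewed independently at integer times. Several such fields are known to homogenise a scalar in a time of order $|\log\kappa|$, where $\kappa$ is the diffusivity. We determine this time exactly to leading order and prove that the transition is abrupt. Almost surely, the relative entropy of a source of dimension $\alpha$ falls linearly in time, and the scalar passes from singular to uniform at an explicit time given by $\alpha$ and the Lyapunov exponents. For a point source this time is $d|\log\kappa|/(2h)$, where $h$ is the sum of the positive exponents. Without diffusion, we identify the exact exponential scale down to which the scalar is mixed. The only assumption is a rank condition, which we verify for the Pierrehumbert model in every dimension and at every amplitude.
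\end{abstract}

\maketitle

\section{Introduction}
A passive scalar $\rho$, stirred by a divergence-free velocity field $u$ and subject to a molecular diffusivity $\kappa\ge0$, evolves according to
\begin{equation}\label{eq:ade}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho\quad\text{on }(0,\infty)\times\T^d,\qquad \rho|_{t=0}=\rho_0.
\end{equation}
We work on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, with the Lebesgue measure normalised to have mass one. Unless stated otherwise, $\rho_0$ is a probability measure. We say that it has \emph{dimension} $\alpha$ if
\[
\lim_{r\to0}\frac{\log\rho_0(B(x,r))}{\log r}=\alpha\quad\text{for $\rho_0$-almost every }x .
\]
This covers point sources, curves, interfaces and self-similar fractals. The distance of a density from equilibrium is measured by $\|\rho-1\|_{L^1}\in[0,2]$ and by the relative entropy $\Ent(\rho):=\int\rho\log\rho$. Both are non-increasing in time, and for $\kappa>0$
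\begin{equation}\label{eq:balance}
\frac{\dd}{\dd t}\Ent(\rho)=-\kappa\int_{\T^d}\frac{|\nabla\rho|^2}{\rho}.
\end{equation}

\subsection{Mixing}
Many velocity fields are now known to create exponentially small scales when $\kappa=0$. Among them are stochastic flows \cite{DKK}, the Pierrehumbert model \cite{Pie,BCG}, and large classes of random compositions of diffeomorphisms \cite{DD}. Deterministic examples appear in \cite{ELM,JZ}, and Melzi \cite{Mel} gave an explicit smooth random example in every dimension. These results bound the mixing scale. Our first aim is to compute it.

Let $\Theta=[0,2\pi]^m$. For $\theta\in\Theta$ and $t\in[0,1)$, let $U_\theta(t,\cdot)$ be a divergence-free field, piecewise continuous in $t$ and smooth in $(\theta,x)$, with all derivatives in $(\theta,x)$ bounded. Given a sequence $\om=(\omega_n)_{n\ge0}$ of independent uniform points of $\Theta$, we set
\[
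u(t,x):=U_{\omega_n}(t-n,x),\qquad t\in[n,n+1).
\]
We write $f_\theta$ for the time-one map of $U_\theta$, and $f^n_\om:=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$.

\begin{definition}\label{def:nd}
The field $u$ is \emph{non-degenerate} if there is $n_0\in\N$ such that, for all $x\ne y$ in $\T^d$ and all $v\in\R^d\setminus\{0\}$, the two maps
\[
\om\mapsto\big(f^{n_0}_\om(x),f^{n_0}_\om(y)\big),\qquad \om\mapsto\big(f^{n_0}_\om(x),Df^{n_0}_\om(x)v\big)
\]
have rank $2d$ at almost every point of $\Theta^{n_0}$.
\end{definition}

When the dependence on $\theta$ is real-analytic, it suffices to find one point of full rank for each map. The following field is non-degenerate by Lemma \ref{lem:example}.

\begin{example}[The Pierrehumbert model on $\T^d$]\label{ex:pie}
Fix an amplitude $a\ne0$, let $m=d$, and read indices modulo $d$. Define
\[
U_\theta(t,x):=d\,a\sin(x_j-\theta_j)\,e_{j+1}\qquad\text{for }t\in\Big[\frac{j-1}d,\frac jd\Big),\quad j=1,\dots,d.
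\]
For $d=2$ these are the alternating sine shears with random phases of \cite{Pie}. Multiplying each shear by a bump function of time with mean one makes $u$ space-time smooth and does not change $f_\theta$.
\end{example}

A non-degenerate field has non-random Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$, with zero sum and $\lambda_1>0$ (Lemma \ref{lem:exponents}). Their partial sums define the concave, piecewise linear function
\[
\Lambda(q):=\lambda_1+\dots+\lambda_k+(q-k)\lambda_{k+1},\qquad k\le q\le k+1,\quad k=0,\dots,d-1 .
\]
It vanishes at $0$ and $d$ and is positive in between. For a measure $\nu$, let $[\nu]_r(x):=\nu(B(x,r))/|B(x,r)|$ be its density at resolution $r$.

\begin{theorem}\label{thm:mix}
Let $u$ be non-degenerate, let $\kappa=0$, and let $\rho_0$ have dimension $\alpha\in(0,d)$. Fix $b>0$ and set $r_n:=\e^{-bn}$. Then, almost surely,
\[
\lim_{n\to\infty}\frac1n\Ent\big([\rho(n)]_{r_n}\big)=\big((d-\alpha)b-\Lambda(\alpha)\big)_+
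\]
and
\[
\lim_{n\to\infty}\big\|[\rho(n)]_{r_n}-1\big\|_{L^1}=\begin{cases}0&\text{if }b<\Lambda(\alpha)/(d-\alpha),\\ 2&\text{if }b>\Lambda(\alpha)/(d-\alpha).\end{cases}
\]
\end{theorem}

Along typical trajectories, $\alpha$-dimensional volumes grow like $\e^{\Lambda(\alpha)n}$. At resolution $r$, the bulk of the scalar can therefore occupy a volume of at most about $r^{d-\alpha}\e^{\Lambda(\alpha)n}$. Theorem \ref{thm:mix} says that the scalar is equidistributed as soon as this count allows.

\subsection{Enhanced dissipation}
For $\kappa>0$, dissipation on the optimal time scale $|\log\kappa|$ was established for stochastic Navier--Stokes flows in \cite{BBP}, for the Pierrehumbert model in \cite{CIS}, and for a smooth field in every dimension in \cite{Mel}; see also \cite{ELM,ACF}. These estimates do not locate the time at which the scalar becomes uniform, nor do they say whether this happens gradually. Our main result answers both questions. Define
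\[
h(\alpha):=\max_{\alpha\le q\le d}\Lambda(q),\qquad \tau_\alpha:=\frac{d-\alpha}{2h(\alpha)},\qquad 0\le\alpha<d .
\]

\begin{theorem}\label{thm:main}
Let $u$ be non-degenerate, let $\rho_0$ have dimension $\alpha\in[0,d)$, and let $\rho^\kappa$ solve \eqref{eq:ade}. Then, almost surely, for every $\tau>0$,
\begin{equation}\label{eq:entropy_law}
\lim_{\kappa\to0}\frac{\Ent\big(\rho^\kappa(\tau|\log\kappa|)\big)}{|\log\kappa|}=\Big(\frac{d-\alpha}2-h(\alpha)\tau\Big)_+
\end{equation}
and
\begin{equation}\label{eq:cutoff}
\lim_{\kappa\to0}\big\|\rho^\kappa(\tau|\log\kappa|)-1\big\|_{L^1}=\begin{cases}2&\text{if }\tau<\tau_\alpha,\\ 0&\text{if }\tau>\tau_\alpha.\end{cases}
\end{equation}
\end{theorem}

In the language of Markov chains, \eqref{eq:cutoff} is a \emph{cutoff} \cite{Dia}, valid for almost every realisation of the velocity. For a point source, $h(0)$ is the sum of the positive exponents, that is, the Kolmogorov--Sinai entropy of the flow. The homogenisation time is then
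\[
T(\kappa)=(1+o(1))\,\frac{d\,|\log\kappa|}{2\sum_{\lambda_i>0}\lambda_i}.
\]
For $\alpha\ge d-1$ only the strongest contraction matters, and $\tau_\alpha=1/(2|\lambda_d|)$. The same value governs square-integrable data, and there the exceptional event does not depend on the datum.

\begin{corollary}\label{cor:L2}
Let $u$ be non-degenerate and fix $\tau,b>0$. Almost surely, every mean-free $\rho_0\in L^2(\T^d)$ satisfies
\begin{align*}
\lim_{\kappa\to0}\big\|\rho^\kappa(\tau|\log\kappa|)\big\|_{L^2}&=\begin{cases}\|\rho_0\|_{L^2}&\text{if }2|\lambda_d|\tau<1,\\0&\text{if }2|\lambda_d|\tau>1,\end{cases}\\
\lim_{n\to\infty}\big\|[\rho^0(n)]_{\e^{-bn}}\big\|_{L^2}&=\begin{cases}\|\rho_0\|_{L^2}&\text{if }b>|\lambda_d|,\\0&\text{if }b<|\lambda_d|.\end{cases}
\end{align*}
\end{corollary}

\subsection{Discussion and organisation of the paper}
Zurek and Paz \cite{ZP} and Latora and Baranger \cite{LB} predicted that a weakly noisy or coarse-grained chaotic system produces entropy at the Kolmogorov--Sinai rate. The case $\alpha=0$ of \eqref{eq:entropy_law} proves this for our flows, all the way to equilibrium. Cutoff in chaotic mixing was observed numerically by Liang and West \cite{LW}. The closest rigorous result that we know is due to Fannjiang and Wo{\l}owski \cite{FW}, who computed the $L^2$ dissipation time of noisy \emph{linear} toral automorphisms by arithmetic methods. For nonlinear Anosov maps, \cite{FNW} gives upper and lower bounds with different constants. We are not aware of an earlier proof of cutoff, or of the exact logarithmic time, for a smooth chaotic velocity field on the torus.

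That the scalar cannot mix sooner follows from a covering argument in the style of Douady and Oesterl\'e \cite{DO}. The difficulty lies in the converse: the filaments fold exponentially many times, and they must be shown not to pile up. The usual tool is the geometric ergodicity of the two-point process \cite{BS,DKK,BCG,CIS}. It is not sharp by itself, because second moments are dominated by rare trajectories with little stretching.

We therefore attach to one of the two particles a weight that records its stretching. Lemma \ref{lem:block} shows that this weight, multiplied by a negative power of the distance between the particles, is almost a supermartingale while they are close. Discarding trajectories of atypical weight then yields the exact rate $\Lambda(q)$. Geometric ergodicity is needed only for pairs that spend a long time apart.

The weight is Falconer's singular value function \cite{Fal}. The use of noise to put nearby points in general position goes back to the dimension formula of Ledrappier and Young \cite{LY}. Truncating to entropically typical paths is a familiar device in proofs of cutoff \cite{BCS,EV}.

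\begin{remark}
Exponential mixing alone does not imply our formulas. Take the product on $\T^4$ of two independent planar Pierrehumbert flows with top exponents $\lambda<\lambda'$. By Theorem \ref{thm:main} applied to each factor, a point source homogenises at $\tau=1/\lambda$, which exceeds $2/(\lambda+\lambda')$. The field of \cite{Mel} is also degenerate: it moves circles parallel to $e_3$ rigidly, so Theorem \ref{thm:mix} fails for it.

Our results concern data that do not depend on $\kappa$. We make no claim about the constant in the worst-case, operator-norm dissipation time.
\end{remark}

Section \ref{sec:prelim} contains the estimates on the two-point process. We treat the non-degeneracy condition in Section \ref{sec:nd}, the exponents in Section \ref{sec:erg}, the weighted contraction in Section \ref{sec:contraction}, and some parabolic and entropy bounds in Section \ref{sec:parabolic}. In Section \ref{sec:proofs} we prove matching upper and lower bounds and deduce the three results above.

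\section{Preliminaries}\label{sec:prelim}

From now on $u$ is non-degenerate. Except in Lemma \ref{lem:example}, we regard $n_0$ consecutive periods as a single one and rescale time, so that $n_0=1$. This multiplies $\kappa$ and the exponents by $n_0$ and does not affect the limits as $\kappa\to0$. The constants $C,c>0$ may depend on $u$ and on parameters that have been fixed, but never on $\kappa$, on the final time or on the resolution.

Let $W,W'$ be independent Brownian motions, independent of $\om$, and let
\[
\dd X_t=u(t,X_t)\dd t+\sqrt{2\kappa}\dd W_t,\qquad \dd Y_t=u(t,Y_t)\dd t+\sqrt{2\kappa}\dd W'_t .
\]
If $X_0$ has law $\rho_0$ and is independent of the noise, then $\rho(t)$ is the conditional law of $X_t$ given $\om$. The pair $(X_n,Y_n)$ is a Markov chain that preserves the Lebesgue measure, and we denote its kernel by $P_\kappa$. For $\kappa=0$ its state space is $\mathcal D:=\{(x,y):x\ne y\}$, which is connected since $d\ge2$. We write
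\[
Z_n:=Y_n-X_n,\qquad \br z:=|z|+\sqrt\kappa ,
\]
where $|z|$ is the distance from $z$ to $0$ in $\T^d$.

For a fixed path $W$, the process $X-\sqrt{2\kappa}W$ solves an ODE whose field is a translate of $u$. Hence the time-one map $\Phi^W_\theta$ of the equation for $X$ is a volume-preserving diffeomorphism, and Gr\"onwall's lemma gives
\begin{equation}\label{eq:close}
\|\Phi^W-f\|_{\mathcal C^2(\Theta\times\T^d)}\le C\sqrt\kappa\max_{[0,1]}|W| .
\end{equation}
Let $\Xi_j:=\max_{t\in[0,1]}(|W_{j+t}-W_j|+|W'_{j+t}-W'_j|)$, which has Gaussian tails. By \eqref{eq:close}, each of $|Z_j|$, $|Z_{j+1}|$ is at most $C$ times the other plus $C\sqrt\kappa\,\Xi_j$. We can therefore fix $L\ge2$, bounding all the norms $\|Df_\theta(x)^{\pm1}\|$, such that for any deterministic initial pair
\begin{gather}
\E\br{Z_1}^p\le L\br{Z_0}^p\qquad\text{for }|p|\le2d,\label{eq:moments}\\
L^{-n}\br{Z_0}\le\br{Z_j}\le L^n\br{Z_0}\qquad\text{if $j\le n$ and }\Xi_0,\dots,\Xi_{j-1}\le n.\label{eq:distortion}
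\end{gather}
The condition on the $\Xi_i$ in \eqref{eq:distortion} fails with probability at most $C\e^{-cn^2}$. Finally, Nash's argument \cite{Nash} is unaffected by a divergence-free drift. For every probability measure $\rho_0$ it gives
\begin{equation}\label{eq:nash}
\|\rho(t)\|_{L^\infty}\le C\kappa^{-d/2},\qquad t\ge\tfrac12,\quad 0<\kappa\le1 .
\end{equation}

\subsection{The non-degeneracy condition}\label{sec:nd}

\begin{lemma}\label{lem:example}
The field of Example \ref{ex:pie} is non-degenerate, with $n_0=3d+3$.
\end{lemma}
\begin{proof}
Fix the initial pair. When a shear of index $j$ begins, let $x$ and $x+z$ be the current positions, and replace its phase $\theta_j$ by $\vartheta:=\theta_j-x_j$. This is a triangular, real-analytic change of variables on the torus of all phases. The shear now acts by
\[
x_{j+1}\mapsto x_{j+1}-a\sin\vartheta,\qquad z_{j+1}\mapsto z_{j+1}+2a\sin(z_j/2)\cos(\vartheta-z_j/2).
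\]
By analyticity, one choice of phases with full rank suffices.

Call the phase $\vartheta=z_j/2+\pi/2$ \emph{idle}, since it leaves $z$ unchanged. Call $z$ \emph{regular} if none of its coordinates lies in $\pi\Z$. If $z_j\ne0$, the new value of $z_{j+1}$ is a non-constant function of $\vartheta$. Thus any $z\ne0$ can be made regular in two periods: stay idle until a shear with $z_j\ne0$ occurs, and use it and the next $d-1$ shears.

For each $j=1,\dots,d$ in turn, make $z$ regular and then run one period in which shear $j$ has phase $\vartheta=z_j/2$ and the others are idle. The derivative of the final state $(x,z)$ with respect to this phase is $(-a\cos(z_j/2)e_{j+1},0)\ne0$. These derivatives span the $x$-directions. Lastly, make $z$ regular and run an idle period. The derivative of $(z_2,\dots,z_d,z_1)$ with respect to its $d$ phases is triangular, with diagonal entries $-2a\sin(z_j/2)\ne0$. Hence the rank is $2d$.

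A tangent vector evolves by $v_{j+1}\mapsto v_{j+1}+av_j\cos\vartheta$. The same argument applies with the phases $\pi/2$ and $0$, calling $v$ regular if none of its coordinates vanishes.
\end{proof}

We use Definition \ref{def:nd} through the following classical fact.

\begin{lemma}\label{lem:tv}
Let $G\in\mathcal C^1(\Theta;\R^k)$ have rank $k$ almost everywhere. Then $G_*\Leb$ is absolutely continuous, and $G'_*\Leb\to G_*\Leb$ in total variation as $G'\to G$ in $\mathcal C^1$.
\end{lemma}
\begin{proof}
Up to a set of arbitrarily small measure, $\Theta$ is a finite disjoint union of closed cubes near each of which $G$, completed by $m-k$ coordinates, is a diffeomorphism. The same then holds for $G'$ close to $G$, and the inverses converge in $\mathcal C^1$. Apply the change of variables formula on each cube and integrate out the added coordinates.
\end{proof}

The next lemma says that the separation of the particles is randomised at its own scale, with a failure probability that decays at any prescribed exponential rate.

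\begin{lemma}\label{lem:regen}
For each $\beta\in(0,1)$ there are $C_\beta,\kappa_\beta>0$ such that, for $\kappa\in[0,\kappa_\beta]$, $J\ge1$ and bounded measurable $g\ge0$,
\begin{equation}\label{eq:regen}
P_\kappa^Jg(x,y)\le C_\beta L^J\br{y-x}^{-d}\int g+\beta^J\sup g .
\end{equation}
\end{lemma}
\begin{proof}
We begin with $J=1$. Lift the maps to $\R^d$ and represent $z=y-x$ in $[-\pi,\pi]^d$. Consider the maps
\[
G_{x,z}(\theta):=\Big(f_\theta(x)-x,\ \frac{f_\theta(x+z)-f_\theta(x)}{|z|}\Big),\qquad z\ne0 .
\]
Together with their limits $(f_\theta(x)-x,Df_\theta(x)v)$, $|v|=1$, they form a compact subset of $\mathcal C^1(\Theta;\R^{2d})$. Every element of this set has full rank almost everywhere. By Lemma \ref{lem:tv} and compactness, there are $C,\eta>0$ such that every $G$ within distance $\eta$ of it satisfies
\[
\E\,\tilde g(G(\omega_0))\le C\int\tilde g+\tfrac\beta2\sup\tilde g\qquad\text{for all }\tilde g\ge0 .
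\]
Choose $R$ with $\PP(\Xi_0>R)\le\beta/2$. Suppose that $|z|\ge K\sqrt\kappa$, and fix Brownian paths with $\Xi_0\le R$. By \eqref{eq:close}, the map $\theta\mapsto(X_1-x,Z_1/|z|)$ is within $CR(\sqrt\kappa+1/K)$ of $G_{x,z}$. This is less than $\eta$ once $K\ge1$ is large and $\kappa$ is small. Undoing the scaling, we obtain
\begin{equation}\label{eq:onestep}
P_\kappa g(x,y)\le C\br z^{-d}\int g+\beta\sup g .
\end{equation}

Suppose instead that $|z|<K\sqrt\kappa$. Given $(\om,W)$, the point $Y_1$ has density at most $C\kappa^{-d/2}$ by \eqref{eq:nash}. Hence $P_\kappa g(x,y)\le\E\,\bar g(X_1)$, where
\[
\bar g(x'):=\min\Big\{\sup g,\ C\kappa^{-d/2}\int g(x',y')\dd y'\Big\}.
\]
The law of $X_1$ does not depend on $y$, so the previous case with a distant second particle gives $\E\,\bar g(X_1)\le C\int\bar g+\beta\sup g$. Since $\kappa^{-d/2}\le(K+1)^d\br z^{-d}$, we again have \eqref{eq:onestep}.

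Now assume that $P^j_\kappa g\le a_j\br z^{-d}+\beta^j\sup g$, which holds for $j=0$ with $a_0=0$. Split $P^j_\kappa g$ into $\min\{P^j_\kappa g,\beta^j\sup g\}$, whose integral is at most $\int g$, and a remainder bounded by $a_j\br z^{-d}$. Apply \eqref{eq:onestep} to the first part and \eqref{eq:moments} to the second. This gives the same bound for $j+1$, with $a_{j+1}=La_j+C\int g$, and \eqref{eq:regen} follows.
\end{proof}

\subsection{Ergodicity and the Lyapunov exponents}\label{sec:erg}

\begin{lemma}\label{lem:erg}
Let $K\subset\mathcal D$ be compact. Uniformly in $\xi\in K$ and in total variation, $P_0^n(\xi,\cdot)\to\Leb$ as $n\to\infty$, and $P^n_\kappa(\xi,\cdot)\to P^n_0(\xi,\cdot)$ as $\kappa\to0$ for each fixed $n$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:tv}, the map $\xi\mapsto P_0(\xi,\cdot)$ is continuous on $\mathcal D$ in total variation. Hence the set $\{P_0g:|g|\le1,\int g=0\}$ has a compact closure $\mathcal K$ for locally uniform convergence on $\mathcal D$. On $\mathcal K$ this topology agrees with that of $L^2$, and $P_0\mathcal K\subset\mathcal K$.

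Suppose that $g\in\mathcal K$ and $\|P_0g\|_{L^2}=\|g\|_{L^2}$. Then $P_0(g^2)=(P_0g)^2$ almost everywhere, hence everywhere by continuity. Thus $g$ equals the constant $P_0g(\xi)$ almost surely under $P_0(\xi,\cdot)$, for every $\xi$. Nearby points have overlapping laws, so $P_0g$ is locally constant. As $\mathcal D$ is connected and the mean is zero, $P_0g=0$, and therefore $g=0$.

By compactness, for each $a>0$ the operator $P_0$ lowers the $L^2$ norm by a definite amount on $\{g\in\mathcal K:\|g\|_{L^2}\ge a\}$. So $P_0^n\to0$ uniformly on $\mathcal K$, which is the first claim.

For $n=1$, the second claim follows from \eqref{eq:close} and Lemma \ref{lem:tv}. In general, write $P_\kappa^n-P_0^n=\sum_{j<n}P_0^j(P_\kappa-P_0)P_\kappa^{n-1-j}$, and note that the measures $P_0^j(\xi,\cdot)$, $\xi\in K$, $j<n$, are supported in one compact subset of $\mathcal D$.
\end{proof}

In particular, the law of $f^n_\om(x)$ tends to $\Leb$ in total variation, uniformly in $x$. The Lebesgue measure is therefore the unique stationary measure of the one-point process, so it is ergodic and the exponents are non-random. Let $\sigma_1(A)\ge\dots\ge\sigma_d(A)$ denote the singular values of a matrix $A$.

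\begin{lemma}\label{lem:exponents}
We have $\lambda_1>0$, and for each $i$
\begin{equation}\label{eq:uniform}
\lim_{n\to\infty}\ \sup_{x\in\T^d}\E\Big|\frac1n\log\sigma_i(Df^n_\om(x))-\lambda_i\Big|=0 .
\end{equation}
\end{lemma}
\begin{proof}
With an integral over $x$ in place of the supremum, \eqref{eq:uniform} follows from the multiplicative ergodic theorem and bounded convergence. Removing the first $J$ factors changes $\log\sigma_i$ by at most $J\log L$, and for large $J$ the law of $f^J_\om(x)$ is uniformly close to $\Leb$. This proves \eqref{eq:uniform}.

If $\lambda_1=0$, then all the exponents coincide. In that case Furstenberg's criterion \cite{Led} (see also \cite{BCG}) provides a measurable family $(\nu_x)$ of probability measures on projective space such that $Df_\theta(x)_*\nu_x=\nu_{f_\theta(x)}$ for almost all $(\theta,x)$. The measure $\nu_x\dd x$ is stationary, so by Lemma \ref{lem:tv} it has a density $k(x,[v])$. The projective action of $A\in\mathrm{SL}_d(\R)$ has Jacobian $|Av|^{-d}$ at a unit vector $v$. Hence $H(x,v):=k(x,[v])|v|^{-d}$ satisfies
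\[
H\big(f_\theta(x),Df_\theta(x)v\big)=H(x,v)\quad\text{for almost all }(\theta,x,v).
\]
For some $(x,v)$, the law of $(f_\theta(x),Df_\theta(x)v)$ is then carried by a level set $\{H=a\}$ with $0<a<\infty$. This set meets each ray at most once, so it is null. That contradicts Lemma \ref{lem:tv}.
\end{proof}

\subsection{The weighted contraction}\label{sec:contraction}
For $A\in\mathrm{SL}_d(\R)$ and $k\le q\le k+1$, define
\[
\Sigma_q(A):=\sigma_1(A)\cdots\sigma_k(A)\,\sigma_{k+1}(A)^{q-k}\ \ge1 .
\]
For $v\in\R^d$ and $R,\varrho>0$ we have
\begin{equation}\label{eq:box}
\big|\{z\in\R^d:|z|\le R,\ |Az+v|\le\varrho\}\big|\le C\prod_{i=1}^d\min\Big\{R,\frac{\varrho}{\sigma_i(A)}\Big\}\le\frac{CR^{d-q}\varrho^q}{\Sigma_q(A)},
\end{equation}
because this set lies in a box aligned with the singular directions of $A$. The following estimate is the core of the paper.

\begin{lemma}\label{lem:block}
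Let $q\in(0,d]$ and $\eps>0$. There are $n\in\N$, $\delta,\kappa_0>0$ and a weight $w\in[1,L^{dn}]$, depending only on $X_0$ and on $(\om,W)$ up to time $n$, with the following property. For $\kappa\in[0,\kappa_0]$ and any deterministic initial pair,
\begin{align}
\E\log w&\ge(\Lambda(q)-\eps)n,\label{eq:weight}\\
\E\big[w\br{Z_n}^{-q}\big]&\le\e^{\eps n}\br{Z_0}^{-q}\qquad\text{if }|Z_0|\le\delta.\label{eq:block}
\end{align}
\end{lemma}
\begin{proof}
Choose $\eta\in(0,1)$ with $L^{(d+1)\eta}<\e^{\eps/2}$, and then $\beta$ with $\beta^\eta L^{3d}<1$. We will take $n$ large, and after that $\delta$ and $\kappa_0$ small. Put $J:=\lfloor\eta n\rfloor$ and
\[
A:=D(f_{\omega_{n-1}}\circ\dots\circ f_{\omega_J})(X_J),\qquad w:=\Sigma_q(A).
\]
The maps in this composition are independent of $X_J$, and $\eta\Lambda(q)\le\eta d\log L<\eps/2$. So \eqref{eq:weight} follows from \eqref{eq:uniform}.

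Write $\ell:=\br{Z_0}$. Let $\mathcal B$ be the event that $L^{-J}\ell\le\br{Z_J}\le L^J\ell$ and $\Xi_J,\dots,\Xi_{n-1}\le n$. By \eqref{eq:distortion}, $\PP(\mathcal B^c)\le C\e^{-cJ^2}$. By \eqref{eq:moments} and the Cauchy--Schwarz inequality, $\mathcal B^c$ contributes at most $\ell^{-q}$ to the left-hand side of \eqref{eq:block} when $n$ is large. On $\mathcal B$, \eqref{eq:distortion} gives
\begin{equation}\label{eq:range}
L^{-2n}\ell\le\br{Z_n}\le L^{2n}\ell .
\end{equation}

Let $\Phi,\Phi'$ be the stochastic flows from time $J$ to time $n$ driven by $W,W'$, and put $v:=\Phi'(X_J)-\Phi(X_J)$. On $\mathcal B$, the points $Z_J$, $Z_n$ and $v$ are close to $0$, and we identify them with vectors. Taylor's formula and \eqref{eq:close} give
\[
Z_n=\Phi'(X_J+Z_J)-\Phi(X_J)=AZ_J+v+O_n(\ell^2).
\]
If $\delta$ and $\kappa_0$ are small, the error is at most $L^{-2n}\ell$. By \eqref{eq:range}, we then have $|AZ_J+v|\le2\br{Z_n}$ on $\mathcal B$.

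Condition on all the noise after time $J$. Then $A$, $v$ and $w$ are functions of $X_J$ alone, while the law of $(X_J,Y_J)$ is unchanged. For $\varrho>0$, apply Lemma \ref{lem:regen} to
\[
g(x,x+z):=\Sigma_q(A(x))\,\mathbf 1\big\{|z|\le L^J\ell,\ |A(x)z+v(x)|\le2\varrho\big\}.
\]
By \eqref{eq:box}, the weight cancels upon integration in $z$, so $\int g\le C(L^J\ell)^{d-q}\varrho^q$. Therefore
\[
\E\big[w\,;\ \mathcal B,\ \br{Z_n}\le\varrho\big]\le CC_\beta L^{(d+1)J}(\varrho/\ell)^q+\beta^JL^{dn}.
\]
Multiply by $\varrho^{-q}$ and sum over the $O(n)$ dyadic scales in \eqref{eq:range}. This yields
\[
\E\big[w\br{Z_n}^{-q};\ \mathcal B\big]\le Cn\big(C_\beta L^{(d+1)J}+\beta^JL^{3dn}\big)\ell^{-q},
\]
with $C$ independent of $n$. By the choice of $\eta$ and $\beta$, \eqref{eq:block} holds for large $n$.
\end{proof}

As a first consequence we recover geometric ergodicity, uniformly in the diffusivity, as in \cite{CIS}.

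\begin{proposition}\label{prop:harris}
There are $C,\gamma,p,\kappa_0>0$ such that, for $\kappa\in[0,\kappa_0]$, $j\ge0$ and bounded measurable $g$,
\[
\Big|P_\kappa^jg(x,y)-\int g\Big|\le C\e^{-\gamma j}\br{y-x}^{-p}\sup|g| .
\]
\end{proposition}
\begin{proof}
We use Harris' theorem in the following form \cite{HM,HMS}. Suppose that a kernel $P$ and a function $V\ge0$ satisfy $PV\le\frac12V+K$. Suppose also that $P(\xi,\cdot)$ and $P(\xi',\cdot)$ have common mass at least $\frac12$ whenever $V(\xi),V(\xi')\le8K$. Then $P$ has a unique invariant probability $\pi$, and $\|P^j(\xi,\cdot)-\pi\|_{TV}\le C\e^{-\gamma j}(1+V(\xi))$, with $C,\gamma$ depending only on $K$.

Apply Lemma \ref{lem:block} with $q=1$ and $\eps=\lambda_1/3$, and put $S:=\log(\br{Z_n}/\br{Z_0})$. If $|Z_0|\le\delta$, Jensen's inequality gives $\E S\ge\lambda_1n/3$. Also $\E\e^{|S|}\le2L^n$ by \eqref{eq:moments}. Taylor expansion shows that $\E\e^{-pS}\le1-c$ for some small $p,c>0$ independent of $\kappa$. Using \eqref{eq:moments} when $|Z_0|>\delta$, we find that $V(x,y):=\br{y-x}^{-p}$ satisfies
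\[
P^n_\kappa V\le(1-c)V+L^n\delta^{-p}.
\]
Hence $P^{nk}_\kappa V\le\frac12V+K$ for all large $k$, with $K$ independent of $k$ and $\kappa$. For small $\kappa$, the set $\{V\le8K\}$ lies in a fixed compact subset of $\mathcal D$. By Lemma \ref{lem:erg}, the overlap condition holds for $P^{nk}_\kappa$ once $k$ is large and $\kappa$ is small. The invariant probability is $\Leb$, and the total variation distance to it is non-increasing in time.
\end{proof}

\subsection{Parabolic and entropy bounds}\label{sec:parabolic}
The next lemma lets us replace $\rho$ by $[\rho]_r$ for $r$ slightly below $\sqrt\kappa$, and reduce the limit $\kappa\to0$ to a sequence.

\begin{lemma}\label{lem:parabolic}
Let $\kappa>0$ be small and let $\rho_0$ be a probability measure. Then
\begin{equation}\label{eq:bv}
\|\rho^\kappa(t)-[\rho^\kappa(t)]_r\|_{L^1}\le Cr\sqrt{|\log\kappa|/\kappa},\qquad t\ge1 .
\end{equation}
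Moreover, if $|\log(\kappa'/\kappa)|\le\eta\le1$, then
\begin{equation}\label{eq:cont}
\|\rho^\kappa(t)-\rho^{\kappa'}(t)\|_{L^1}\le Ct\sqrt{\eta|\log\kappa|},\qquad t\in\N .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:nash}, $\Ent(\rho^\kappa(t-\frac12))\le C|\log\kappa|$. The right-hand side of \eqref{eq:balance} is at most $-\kappa\|\nabla\rho\|_{L^1}^2$. Hence $\|\nabla\rho^\kappa(s)\|^2_{L^1}\le C|\log\kappa|/\kappa$ for some $s\in[t-\frac12,t]$. Differentiating \eqref{eq:ade} shows that $\|\nabla\rho^\kappa\|_{L^1}$ grows by at most a constant factor between $s$ and $t$. This proves \eqref{eq:bv}.

By $L^1$ contraction and telescoping, it suffices to prove \eqref{eq:cont} for $t=1$. Drive the two diffusions by the same Brownian motion from the same point. At time one, their conditional mean distance given $\om$ is at most $C\eta\sqrt\kappa$. Thus $\|[\rho^\kappa(1)]_r-[\rho^{\kappa'}(1)]_r\|_{L^1}\le C\eta\sqrt\kappa/r$. Now take $r=\sqrt{\eta\kappa}$ and use \eqref{eq:bv}.
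\end{proof}

We also record three elementary inequalities. Let $g,g'\ge0$ have mass at most one, let $M\ge1$, and let $E\subset\T^d$ have positive measure. Then
\begin{gather}
|\Ent(g)-\Ent(g')|\le1+(1+\log M)\|g-g'\|_{L^1}\qquad\text{if }g,g'\le M,\label{eq:E1}\\
\Big(\int_Eg\Big)\log\frac1{|E|}-1\le\Ent(g)\le\log\big(1+\|g\|_{L^2}^2\big).\label{eq:E2}
\end{gather}
The first holds because $s\log s$ is within $1/\e$ of $s\log_+s$, which is $(1+\log M)$-Lipschitz on $[0,M]$. The other two follow from Jensen's inequality.

\section{Proofs of the main results}\label{sec:proofs}

Both theorems rest on the next two propositions, which hold with or without diffusion.

\subsection{The upper bound}
Define the regularised Riesz energy
\[
I_q:=\iint\br{y-x}^{-q}\dd\rho_0(x)\dd\rho_0(y).
\]

\begin{proposition}\label{prop:upper}
Let $q\in(0,d]$ and $\eps,b>0$. There are $n\in\N$ and $C,c,\kappa_0>0$ with the following property. Let $\kappa\in[0,\kappa_0]$, $t\in n\N$, $r\in[\e^{-bt},1]$ and $I_q<\infty$. Then there is a measure $0\le\tilde\rho\le\rho(t)$, depending on $\om$, such that $\E\tilde\rho(\T^d)\ge1-C\e^{-ct}$ and
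\begin{equation}\label{eq:upper}
\E\big\|[\tilde\rho]_r-1\big\|_{L^2}^2\le C\e^{-ct}+Cr^{-d}(r+\sqrt\kappa)^q\,\e^{-(\Lambda(q)-\eps)t}I_q .
\end{equation}
\end{proposition}
\begin{proof}
It suffices to prove \eqref{eq:upper} with $\eps$ replaced by $\eps':=(3+(d+1)\log L)\eps$, and for large $t$. Take $n,\delta$ from Lemma \ref{lem:block} and write $t=Nn$. Start the two-point process from $\rho_0\otimes\rho_0$. Let $w_k$ be the weight of the block $[kn,(k+1)n]$, and set
\[
\mathcal G:=\Big\{\prod_{k<N}w_k\ge\e^{(\Lambda(q)-2\eps)t}\Big\},\qquad\tilde\rho(E):=\PP(X_t\in E,\ \mathcal G\mid\om).
\]
By \eqref{eq:weight} and the Azuma--Hoeffding inequality, $\PP(\mathcal G^c)\le\e^{-ct}$. This is the claim about the mass of $\tilde\rho$.

Let $K$ be the convolution of the normalised indicator of $B(0,r)$ with itself. Then $\int K=1$, $\sup K\le C\e^{dbt}$, and
\begin{equation}\label{eq:kernel}
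K(z)\le Cr^{-d}(r+\sqrt\kappa)^q\br z^{-q}.
\end{equation}
The two particles are independent given $\om$, so
\begin{equation}\label{eq:second}
\E\big\|[\tilde\rho]_r-1\big\|^2_{L^2}\le\E[K(Z_t);\mathcal G]-1+2\PP(\mathcal G^c).
\end{equation}
Call an index $k\in\{0,\dots,N-1\}$ \emph{wide} if $|Z_{kn}|>\delta$, and let $M$ be the number of wide indices. We split the expectation according to the size of $M$.

\emph{Pairs that stay close.} A block that starts at a wide index satisfies \eqref{eq:block} with $L^{(d+1)n}$ in place of $\e^{\eps n}$, by \eqref{eq:moments} and $w\le L^{dn}$. The Markov property therefore gives
\[
\E\Big[L^{-(d+1)nM}\br{Z_t}^{-q}\prod_{k<N}w_k\Big]\le\e^{\eps t}I_q .
\]
Together with \eqref{eq:kernel} and the definition of $\mathcal G$, this yields
\begin{equation}\label{eq:closepairs}
\E[K(Z_t);\ \mathcal G,\ M\le\eps N]\le Cr^{-d}(r+\sqrt\kappa)^q\e^{-(\Lambda(q)-\eps')t}I_q .
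\end{equation}

\emph{Pairs that separate.} We claim that
\begin{equation}\label{eq:claim}
P^j_\kappa g(\xi)\le(1+C\e^{-ct})\int g+C\e^{-t}
\end{equation}
whenever $j\ge\eps t/2$, the point $\xi$ lies in $\mathcal D_\delta:=\{|y-x|>\delta\}$, and $0\le g\le\sup K$ vanishes outside $\mathcal D_\delta$.

To see this, let $\gamma$ be as in Proposition \ref{prop:harris}. Choose $\eta\in(0,\eps/4)$ with $L^{(d+1)\eta}\le\e^{\gamma\eps/8}$, and then $\beta$ with $\beta^\eta\le\e^{-db-1}$. Put $J:=\lfloor\eta t\rfloor$. At points with $\br{y-x}\ge\delta L^{-J}$ we bound $P^J_\kappa g$ by Lemma \ref{lem:regen}. From any other point, \eqref{eq:distortion} shows that the chain lies in $\mathcal D_\delta$ at time $J$ with probability at most $C\e^{-cJ^2}$. Hence
\[
\sup P^J_\kappa g\le C\e^{\gamma\eps t/8}\int g+C\e^{-t}.
\]
The function $P^J_\kappa g$ has the same integral as $g$, and $j-J\ge\eps t/4$. Applying Proposition \ref{prop:harris} to it proves \eqref{eq:claim}.

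Let $\nu_k$ be the law of $(X_{kn},Y_{kn})$ restricted to the event that $k$ is the first wide index. These measures have total mass at most one. Define also
\[
g_l(\xi):=\E\big[K(Z_t);\ l\text{ is the last wide index}\ \big|\ (X_{ln},Y_{ln})=\xi\big].
\]
If the chain is started from its invariant measure $\Leb$, the expectation of $K(Z_t)$ equals one. Consequently $\sum_l\int g_l\le1$. When $M>\eps N$, the first and last wide indices differ by at least $\eps N/2$. By the Markov property and \eqref{eq:claim},
\begin{equation}\label{eq:farpairs}
\E[K(Z_t);\ M>\eps N]\le\sum_{l-k\ge\eps N/2}\int P_\kappa^{(l-k)n}g_l\dd\nu_k\le1+C\e^{-ct}+CN^2\e^{-t}.
\end{equation}
Inserting \eqref{eq:closepairs} and \eqref{eq:farpairs} into \eqref{eq:second} finishes the proof.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
Let $s\in\R$ and $\eps>0$. There are $n\in\N$ and $C,c,\delta>0$ with the following property. Let $t\in n\N$, and let $r>0$ and $r':=r\e^{st}$ satisfy
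\[
\max\{r,r'\}\le\delta,\qquad t\sqrt\kappa\le\delta\min\{r,r'\}.
\]
Suppose that $\rho_0$ is carried by $\mathcal N$ balls of radius $r'$. Then there is a set $E$, depending on $\om$, which is a union of at most
\[
\mathcal N\exp\Big(t\sum_{i=1}^d(\lambda_i+s)_++\eps t\Big)
\]
balls of radius $r$ and satisfies $\E[\rho(t)(E^c)]\le C\e^{-ct}$.
\end{proposition}
\begin{proof}
Write $t=Nn$ and $\varrho_k:=r'\e^{-skn}$, so that $\varrho_0=r'$ and $\varrho_N=r$. Let $F_k$ be the flow map of $u$ from time $kn$ to time $(k+1)n$, and put
\[
\psi_k(x):=\prod_{i=1}^d\max\big\{1,\e^{sn}\sigma_i(DF_k(x))\big\}.
\]
If $\delta$ is small in terms of $n$, then $\psi_k$ varies by a factor at most $2$ on $B(x,\varrho_k)$. Moreover, $F_k(B(x,\varrho_k))$ lies within $\varrho_{k+1}$ of an ellipsoid with semi-axes $\varrho_k\sigma_i(DF_k(x))$. The $\varrho_{k+1}$-neighbourhood of this image can thus be covered by at most $C_d\psi_k(x)$ balls of radius $\varrho_{k+1}$ centred on a fixed grid, where $C_d$ depends only on $d$. Call these balls the children of $B(x,\varrho_k)$. Starting from the $\mathcal N$ given balls, we obtain a forest of depth $N$ that depends only on $\om$.

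Let $\Pi:=\exp(t\sum_i(\lambda_i+s)_++\eps t)$. Call a branch \emph{light} if the product of the numbers of children along it is at most $\Pi$. Each root has at most $\Pi$ light branches, since a uniform random descent follows each of them with probability at least $1/\Pi$. Let $E$ be the union of the final balls of all light branches.

Outside an event of probability $C\e^{-ct^2}$, we have $\Xi_j\le t$ for all $j<t$. Then \eqref{eq:close} gives
\begin{equation}\label{eq:jumps}
|X_{(k+1)n}-F_k(X_{kn})|\le C_nt\sqrt\kappa ,
\end{equation}
which is at most $\varrho_{k+1}$ for small $\delta$. So the sequence $(X_{kn})$ follows a branch. By \eqref{eq:uniform}, we can fix $n$ so large that
\[
\sup_x\E\log\big(2C_d\psi_k(x)\big)\le n\Big(\sum_i(\lambda_i+s)_++\frac\eps2\Big).
\]
Since $F_k$ is independent of the past, the Azuma--Hoeffding inequality gives $\prod_k2C_d\psi_k(X_{kn})\le\Pi$ outside an event of probability $\e^{-ct}$. In that case the branch is light and $X_t\in E$.
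\end{proof}

\subsection{Proof of Theorem \ref{thm:mix}}\label{sec:proofmix}
We first make a reduction that serves for both theorems. By Egorov's theorem, the limit defining the dimension of $\rho_0$ is uniform on a set of $\rho_0$-measure at least $1-\eta$. Replacing $\rho_0$ by its normalised restriction to this set changes all the densities under consideration by at most $2\eta$ in $L^1$. These densities are bounded by $Cr_n^{-d}$ or $C\kappa^{-d/2}$. By \eqref{eq:E1}, the normalised entropies therefore change by $O(\eta)+o(1)$. As $\eta$ is arbitrary, we may assume that for every $\eps>0$ there is $C$ such that, for all $r\le1$,
\begin{gather}
\rho_0(B(x,r))\le Cr^{\alpha-\eps}\quad\text{for all }x,\label{eq:frostman}\\
\rho_0\text{ is carried by }Cr^{-\alpha-\eps}\text{ balls of radius }r.\label{eq:cover}
\end{gather}

Now let $\kappa=0$. We denote the time by $t$, and put $r=\e^{-bt}$ and $D:=(d-\alpha)b-\Lambda(\alpha)$. The flow over a bounded number of initial periods is uniformly bi-Lipschitz, so it preserves \eqref{eq:frostman} and \eqref{eq:cover}. By conditioning on those periods, the estimates below extend from multiples of the block length to all integer times, also in the original unit of time.

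For the upper bounds, take $q=\alpha-2\eps>0$. Then $I_q<\infty$ by \eqref{eq:frostman}, and Proposition \ref{prop:upper} gives
\[
\E\big\|[\rho(t)]_r-[\tilde\rho]_r\big\|_{L^1}\le C\e^{-ct},\qquad\E\big\|[\tilde\rho]_r-1\big\|^2_{L^2}\le C\e^{-ct}+C\e^{(D+O(\eps))t}.
\]
If $D<0$ and $\eps$ is small, both bounds are summable in $t$, so $[\rho(t)]_r\to1$ in $L^1$ almost surely. For any $D$, Markov's inequality and the Borel--Cantelli lemma show that, almost surely, $\|[\tilde\rho]_r\|_{L^2}^2\le\e^{(D_++O(\eps))t}$ for large $t$. By \eqref{eq:E1} and \eqref{eq:E2},
\[
\limsup_{t\to\infty}\frac1t\Ent([\rho(t)]_r)\le D_++O(\eps).
\]

For the lower bounds we may suppose that $D>0$. Take $s:=-\lambda_{\lceil\alpha\rceil}$. The definition of $\Lambda$, its concavity and $\Lambda(d)=0$ give
\begin{equation}\label{eq:legendre}
\sum_i(\lambda_i+s)_+=\Lambda(\alpha)+\alpha s,\qquad(d-\alpha)s\le\Lambda(\alpha).
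\end{equation}
In particular $s<b$, so $r'=r\e^{st}\to0$ and Proposition \ref{prop:lower} applies. By \eqref{eq:cover}, the $r$-neighbourhood $E'$ of $E$ satisfies
\[
|E'|\le Cr^d(r\e^{st})^{-\alpha-\eps}\e^{(\Lambda(\alpha)+\alpha s+\eps)t}=C\e^{-(D-O(\eps))t}.
\]
Moreover $\int_{E'}[\rho(t)]_r\ge\rho(t)(E)\to1$ almost surely. Hence the $L^1$ distance to equilibrium tends to $2$. By \eqref{eq:E2}, we also have $\liminf\frac1t\Ent([\rho(t)]_r)\ge D-O(\eps)$. Letting $\eps\to0$ along a sequence proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
We again assume \eqref{eq:frostman} and \eqref{eq:cover}. Both quantities in the theorem are monotone in time, so it suffices to treat a fixed rational $\tau$. Put
\[
D:=\frac{d-\alpha}2-h(\alpha)\tau,\qquad\kappa_j:=\exp(-j^{1/5}).
\]
For $\kappa\in[\kappa_{j+1},\kappa_j]$ we have $|\log(\kappa/\kappa_j)|\le|\log\kappa_j|^{-4}$. By \eqref{eq:cont}, the solutions with diffusivities $\kappa$ and $\kappa_j$ differ by $o(1)$ in $L^1$ at all integer times $t\le C|\log\kappa_j|$, uniformly in $\om$. In view of \eqref{eq:nash} and \eqref{eq:E1}, it is enough to argue along $\kappa=\kappa_j$.

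By monotonicity we may also take $t=\tau|\log\kappa|+O(1)$ to be a multiple of the block length. We round down for upper bounds and up for lower bounds. Note that $\sum_j\kappa_j^c<\infty$ for every $c>0$.

For the upper bounds, choose $q\in[\alpha,d]$ with $\Lambda(q)=h(\alpha)$. Then $q>0$, because $h(\alpha)>0$. Summing \eqref{eq:frostman} over the dyadic scales above $\sqrt\kappa$ gives $I_q\le C\kappa^{-(q-\alpha+\eps)/2}$. Apply Proposition \ref{prop:upper} with $r=\kappa^{1/2+\eps}$ and $b=2/\tau$. Together with \eqref{eq:bv}, it gives
\[
\E\big\|\rho^\kappa(t)-[\tilde\rho]_r\big\|_{L^1}\le C\kappa^c,\qquad\E\big\|[\tilde\rho]_r-1\big\|^2_{L^2}\le C\kappa^c+C\kappa^{-D-O(\eps)}.
\]
We conclude as in Section \ref{sec:proofmix}. Almost surely, $\rho^\kappa(t)\to1$ in $L^1$ if $D<0$, and in all cases
\[
\limsup_{\kappa\to0}\frac{\Ent(\rho^\kappa(t))}{|\log\kappa|}\le D_++O(\eps).
\]

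For the lower bounds, suppose that $D>0$. Take $s:=\max\{-\lambda_{\lceil\alpha\rceil},0\}$ if $\alpha>0$, and $s:=0$ if $\alpha=0$. If $s>0$, then $\Lambda$ decreases on $[\alpha,d]$, so $h(\alpha)=\Lambda(\alpha)$ and \eqref{eq:legendre} applies. If $s=0$, then $h(\alpha)=\sum_i(\lambda_i)_+$. In both cases
\[
\sum_i(\lambda_i+s)_+=h(\alpha)+\alpha s,\qquad s\tau\le\frac{h(\alpha)\tau}{d-\alpha}<\frac12 .
\]
Take $r=\kappa^{1/2-\eps}$ with $\eps$ small. Then $r\le r'=r\e^{st}\to0$ and $t\sqrt\kappa/r\to0$, so Proposition \ref{prop:lower} applies. By \eqref{eq:cover}, it produces a set with
\[
|E|\le Cr^d(r\e^{st})^{-\alpha-\eps}\e^{(h(\alpha)+\alpha s+\eps)t}\le C\kappa^{D-O(\eps)},\qquad\E\int_{E^c}\rho^\kappa(t)\le C\kappa^c .
\]
Almost surely, $\int_E\rho^\kappa(t)\to1$. Thus $\|\rho^\kappa(t)-1\|_{L^1}\to2$, and \eqref{eq:E2} gives
\[
\liminf_{\kappa\to0}\frac{\Ent(\rho^\kappa(t))}{|\log\kappa|}\ge D-O(\eps).
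\]
Letting $\eps\to0$ along a sequence proves \eqref{eq:entropy_law} and \eqref{eq:cutoff}. \qed

\subsection{Proof of Corollary \ref{cor:L2}}
The maps $\rho_0\mapsto\rho(t)$ and $\rho_0\mapsto[\rho(t)]_r$ are contractions of $L^2$. By separability, it suffices to treat one mean-free Lipschitz datum. The solutions are then uniformly bounded, so $L^1$ and $L^2$ convergence are equivalent. The reductions to $\kappa=\kappa_j$ and to multiples of the block length apply as before.

Write $\rho_0$ as a multiple of $\mu-1$, where $\mu$ is a bounded probability density. Then $\mu$ satisfies \eqref{eq:frostman} with $\alpha=d-1$, and this is the only property of the datum used for the upper bounds in Sections \ref{sec:proofmix} and \ref{sec:proofmain}. Since $\Lambda(d-1)=h(d-1)=|\lambda_d|$, both limits equal to zero follow.

We treat the other two limits together. In the diffusive case take $r=0$, with the convention $[\rho]_0=\rho$. In the inviscid case take $r=\e^{-bt}$. Let $X_0$ be uniform on $\T^d$, let $\zeta$ be an independent uniform point of $B(0,r)$ (so $\zeta=0$ if $r=0$), and put $\hat X:=(f^t_\om)^{-1}(X_t+\zeta)$. Then
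\[
\int[\rho(t)]_r\;\rho_0\circ(f^t_\om)^{-1}=\E\big[\rho_0(X_0)\rho_0(\hat X)\mid\om\big].
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:return}
0\le\|\rho_0\|_{L^2}\big(\|\rho_0\|_{L^2}-\|[\rho(t)]_r\|_{L^2}\big)\le C\,\E\big[|\hat X-X_0|\mid\om\big].
\end{equation}

Write $t=Nn$, let $F_k$ be as in the proof of Proposition \ref{prop:lower}, and set
\[
a_k:=2\|DF_k(X_{kn})^{-1}\|\ge1,\qquad\Delta_k:=|X_{kn}-f^{kn}_\om(\hat X)| .
\]
Fix $n$ large. By \eqref{eq:uniform} and the Azuma--Hoeffding inequality, outside an event of probability $C\e^{-ct}$ we have both \eqref{eq:jumps} and $\prod_ka_k\le\e^{(|\lambda_d|+\eps)t}$. Now $\Delta_N\le r$. Taylor's formula for $F_k^{-1}$ gives
\[
\Delta_k\le a_k(\Delta_{k+1}+C_nt\sqrt\kappa)
\]
as long as the bracket is below a constant depending on $n$. Under either hypothesis, $2|\lambda_d|\tau<1$ or $b>|\lambda_d|$, the quantity
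\[
\e^{(|\lambda_d|+\eps)t}\big(r+C_nt^2\sqrt\kappa\big)
\]
is exponentially small in $t$ when $\eps$ is small. By backward induction it bounds every $\Delta_k$. Thus $\E|\hat X-X_0|\le C\e^{-ct}$, and \eqref{eq:return} together with the Borel--Cantelli lemma completes the proof. \qed

\end{document}
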